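\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title[Chern numbers and zero cycles in positive characteristic]{Chern numbers and zero cycles on varieties over fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\SH}{\mathrm{SH}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{abstract}
Let $K$ be any field of characteristic $p$ with $[K:K^p]=p^r$. We prove that a smooth projective variety over $K$ has a zero cycle of degree prime to $p$ unless its cobordism class lies in the ideal $(p,v_1,\dots,v_r)$. The conclusion passes to all degenerations of the variety, and the ideal is optimal. This gives a theorem of Chevalley--Warning type, at the prime $p$, for arbitrary varieties over all such fields.
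\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Our main theorem shows that in characteristic $p$ the Chern numbers of a variety can force it to have points of degree prime to $p$.

\begin{thm}\label{thm:main}
Let $K$ be a field of characteristic $p>0$ with $[K:K^p]=p^r$, and let $X$ be a smooth projective variety over $K$. If the cobordism class $[X]$ is not in the ideal $I_{r+1}=(p,v_1,\dots,v_r)$, then $X$ has a closed point of degree prime to $p$.
\end{thm}

Here smooth varieties are assumed to be equidimensional, and $[X]$ is the element of the complex cobordism ring $\LL$ with the same Chern numbers as $X$ \cite{merkurjev-oriented}. The element $v_i$ is the coefficient of $x^{p^i}$ in the $p$-series $[p](x)$ of the universal formal group law, and $I_s=(p,v_1,\dots,v_{s-1})$. We call $r$ the $p$-rank of $K$.

The hypothesis depends only on $X_{\overline K}$. If $K$ is perfect, it holds when $\chi(X,\mc O_X)$ is prime to $p$. For any $r$, it holds when $\dim X=p^s-1$ with $s>r$ and the additive Chern number of $X$ is not divisible by $p^2$. Nothing is assumed about rational curves or Chow groups, and $X$ may be of general type.

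There is no such theorem in characteristic $0$ with cohomological dimension in place of $p$-rank. Indeed, for $p=2$ a quadric of dimension $2^s-1$ has class outside $I_s$, and Merkurjev \cite{merkurjev-u} constructed anisotropic quadrics of every dimension over fields of cohomological dimension $2$.

\smallskip
Over finite fields, Esnault \cite{esnault} proved that smooth projective varieties with trivial Chow group of zero cycles have rational points, and Fakhruddin and Rajan \cite{fr} extended this to their degenerations. Theorem \ref{thm:main} extends in the same way:

\begin{cor}\label{cor:degen}
Let $K$ have $p$-rank $r$ and let $f:X\to Y$ be a proper morphism of varieties over $K$, with $Y$ smooth and irreducible. Suppose that the generic fibre $Z$ is smooth and projective and that $[Z]\notin I_{r+1}$. Then for every $y\in Y(K)$ the fibre $f^{-1}(y)$ has a closed point of degree prime to $p$.
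\end{cor}

Applied to linear systems, this gives:

\begin{cor}\label{cor:cw}
Let $K$ have $p$-rank $r$, let $P$ be a smooth projective variety of dimension $n$ over $K$, and let $H$ be a very ample line bundle with $c_1(H)^n$ of degree prime to $p$. Let $d_1,\dots,d_m$ be positive integers and let $e_i$ be the largest power of $p$ dividing $d_i$. If
\[
e_1^{r+1}+\dots+e_m^{r+1}\le n,
\]
then any sections $s_i\in H^0(P,H^{\otimes d_i})$ have a common zero over an extension of $K$ of degree prime to $p$.
\end{cor}

In particular, a field of $p$-rank $r$ whose absolute Galois group is a pro-$p$ group is $C_{r+1}$. For one quadratic form in characteristic $2$ this is the classical bound $2[K:K^2]$ on the dimension of an anisotropic form; see \cite{mmw}. The exponent $r+1$ cannot be lowered (Remark \ref{rem:sharp}). Nor can one do without the extension, since there are quasi-finite fields of characteristic $p$ which are not $C_i$ for any $i$ \cite{chipchakov}.

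Fakhruddin and Rajan asked whether low degree intersections in an arbitrary smooth projective variety have points over every $C_1$ field. We do not settle this question. We do obtain the following case of it, for the $C_1$ fields just mentioned.

\begin{cor}\label{cor:fr}
Let $K$ be a perfect field of characteristic $p$ whose absolute Galois group is a pro-$p$ group. Let $P$ be a smooth projective geometrically irreducible Frobenius split variety of positive dimension over $K$, and let $L_1,\dots,L_m$ be very ample line bundles with $(\omega_P\otimes L_1\otimes\dots\otimes L_m)^{-1}$ ample. Then any sections of the $L_i$ have a common zero in $P(K)$.
\end{cor}

The next corollary is the $p$-primary part of the property $C_i^q$ of Kato and Kuzumaki \cite{kk}, with hypersurfaces of low degree replaced by arbitrary varieties. Let $N_q(X)\subset K^M_q(K)$ be the subgroup of the Milnor $K$-group generated by norms from the closed points of $X$.

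\begin{cor}\label{cor:kk}
Let $K$ have $p$-rank $r$, and let $i\ge1$, $q\ge0$ satisfy $i+q\ge r+1$. If $X$ is smooth and projective over $K$ and $[X]\notin I_i$, then $K^M_q(K)/N_q(X)$ is killed by an integer prime to $p$.
\end{cor}

With no assumption on the $p$-rank, the method bounds the inseparability needed to get a point:

\begin{thm}\label{thm:twist}
Let $X$ be a smooth projective variety over any field $K$ of characteristic $p$, with $[X]\notin I_s$. If $(p^s-1)p^{es}>\dim X$, then $X$ has a closed point of degree prime to $p$ over $K^{1/p^e}$.
\end{thm}

For a Severi--Brauer variety of dimension $p^e-1$ and $s=1$, this says that an algebra of degree $p^e$ is split by $K^{1/p^e}$, which is due to Albert \cite{albert}.

\bigskip
The closest earlier results are those of Esnault, Levine and Wittenberg \cite{elw} and Wittenberg \cite{wittenberg}, which relate the index and the groups $N_q(X)$ to Euler characteristics over henselian fields. The ideals $I_s$ play a similar role in the fixed point theory of Conner and Floyd \cite{cf}.

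Our proofs use a degree formula for Morava $K$-theory, of the kind introduced by Rost and by Levine and Morel \cite{lm} (see \cite{haution} for the Euler characteristic in characteristic $p$, and \cite{vishik} for isotropy with respect to Morava $K$-theories). We need it at the characteristic, where neither resolution of singularities nor the Hopkins--Morel theorem is available. We obtain it by specialising motivic spectra from characteristic $0$, a device used by Frankland and Spitzweck \cite{fs} for the Steenrod algebra.

The key step is to apply the degree formula to one inseparable quotient of degree $p$ at a time. This shows that Frobenius divides by $p^s$ the dimension in which the $s$-th Morava $K$-theory of a variety is detected (Proposition \ref{prop:frob}). Weil restriction from $K^{1/p}$ to $K$ multiplies dimensions only by $p^r$. For $s>r$ the dimension is therefore zero.

\section{A degree formula at the characteristic}

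\subsection{}\label{sec:facts}
We first list the results from homotopy theory that are used. Write $\SH(S)$ for the stable motivic homotopy category of a scheme $S$. For $E\in\SH(\F_p)$, a field $K$ of characteristic $p$ and $\pi:Y\to\Spec K$ quasi-projective, the Borel--Moore homology of $Y$ is
\[
E_{a,b}(Y/K)=\Hom_{\SH(Y)}(\Sigma^{a,b}\mathbf 1,\pi^!E_K).
\]
For $Y=\Spec K$ we write $E_{a,b}(K)$, and similarly in characteristic $0$. For a finitely generated abelian group $G$, $HG$ denotes the motivic cohomology spectrum. We grade $\LL=\Z[a_1,a_2,\dots]$ by dimension, so $a_i\in\LL_i$.

\begin{enumerate}
\item Borel--Moore homology has proper pushforwards, localisation sequences, fundamental classes, and specialisation maps over discrete valuation rings \cite{djk}. All of these are natural in $E$.

\item Spectra pulled back from $\F_p$ satisfy absolute purity on regular $\F_p$-schemes \cite[Appendix C]{dfjk}. So if $W$ is integral of dimension $w$ over $K$, and $U$ runs over its nonempty open subsets, then
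\[
\varinjlim_U E_{a,b}(U/K)\cong E_{a-2w,b-w}(K(W)).
\]

\item Let $i$ and $j$ be the inclusions of the closed and generic points of $\Spec\Z_{(p)}$. There is an oriented ring spectrum $H\Z$ over $\Z_{(p)}$ whose pullbacks by $i$ and $j$ are the usual ones, and $i^!H\Z\cong\Sigma^{-2,-1}H\Z$ \cite{spitzweck}.

\item Over $\Q$ one has $\MGL_{2n,n}(\Q)=\LL_n$ and $\MGL/(a_1,a_2,\dots)\cong H\Z$. The spectrum $\MGL$ is effective, and its $n$-th slice is $\Sigma^{2n,n}H\LL_n$, compatibly with the first identification \cite[Sections 7 and 8]{hoyois}. The Landweber--Novikov operations on $\LL$ are induced by maps $\MGL\to\Sigma^{2c,c}\MGL$ \cite{nso}.

\item The prime ideals of $\LL$ which contain $p$ and are stable under these operations are the $I_s$ and their union \cite{landweber}. Modulo $p$ and decomposable elements, $v_s$ is a nonzero multiple of $a_{p^s-1}$. Modulo $I_s$, the series $[p](x)$ begins with $v_sx^{p^s}$.
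\end{enumerate}

\subsection{}
Let $\Psi=i^*j_*:\SH(\Q)\to\SH(\F_p)$. For $T\in\SH(\Q)$ and a field $F$ of characteristic $p$, adjunction and pullback give a natural map
\begin{equation}\label{eq:comp}
T_{2n,n}(\Q)\longrightarrow(\Psi T)_{2n,n}(F).
\end{equation}
Say that $T$ \emph{has layers} $(G_l)_{l\in\Z}$ if almost all $G_l$ are zero and there is a tower $\dots\to T_{l+1}\to T_l\to\cdots$, with $T_l=0$ for $l\gg0$ and $T_l=T$ for $l\ll0$, in which the cone of $T_{l+1}\to T_l$ is $\Sigma^{2l,l}HG_l$.

\begin{lem}\label{lem:psi}
Suppose that $T$ has layers $(G_l)$. Then $(\Psi T)_{2n-1,n}(F)=0$ and \eqref{eq:comp} is an isomorphism for all $n$. The maps
\[
\Psi T\longleftarrow\Psi T_n\longrightarrow\Psi\Sigma^{2n,n}HG_n\longleftarrow\Sigma^{2n,n}HG_n
\]
induce isomorphisms on $(-)_{2n,n}(F)$, so this group is $G_n$.
\end{lem}

\begin{proof}
By (3), the localisation triangle reads
\[
HG\longrightarrow\Psi HG\longrightarrow\Sigma^{-1,-1}HG .
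\]
The motivic cohomology $H^{a,b}$ of a field vanishes if $b<0$, if $a>b$, or if $b=0$ and $a\ne0$. Hence for $\epsilon\in\{-1,0,1\}$ the group $(\Psi\Sigma^{2l,l}HG)_{2n+\epsilon,n}(F)$ vanishes unless $(\epsilon,l)=(0,n)$ or $(1,n+1)$. In the first case the left map of the triangle identifies it with $H^{0,0}(F,G)=G$. The same vanishing holds for $\Sigma^{2l,l}HG$ over $\Q$, and \eqref{eq:comp} is the identity of $G$ when $l=n$.

It follows that $\Psi T$ has no homotopy over $F$ in degree $(2n-1,n)$, that $\Psi T_{n+1}$ has none in degrees $(2n,n)$ and $(2n-1,n)$, and that $\Psi(T/T_n)$ has none in degrees $(2n+1,n)$ and $(2n,n)$. The same is true over $\Q$ without $\Psi$. The lemma follows from the long exact sequences.
\end{proof}

\subsection{}
For the rest of this section fix $s\ge1$, put $\nu=p^s-1$, and fix a multiple $N=M\nu\ge0$ of $\nu$. Define
\[
T=\MGL/\big(p,\ a_\nu^{M+1},\ a_i\ (i\ne\nu)\big)\in\SH(\Q),\qquad E=\Psi T .
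\]
Thus $T$ is a truncated connective Morava $K$-theory. Filtering by powers of $a_\nu$ and using (4), we see that $T$ has layers $G_l=\Z/p$ for $l=0,\nu,\dots,M\nu$ and $G_l=0$ otherwise. Let $\varphi:\LL\to\F_p[a_\nu]$ be the quotient by $p$ and the $a_i$ with $i\ne\nu$. The map $\LL_N\to T_{2N,N}(\Q)=\F_p\cdot a_\nu^M$ is $\varphi$.

For $Y$ quasi-projective over a field $K$ of characteristic $p$, put
\[
A(Y)=E_{2N,N}(Y/K).
\]
For $W$ integral, let $A(\eta_W)$ be the limit of $A(U)$ over the nonempty open subsets $U\subset W$.

\begin{lem}\label{lem:A}
\begin{enumerate}
\item[(a)] For $Z\subset Y$ closed, the sequence
\[
A(Z)\to A(Y)\to A(Y\setminus Z)\to0
\]
is exact.
\item[(b)] $A(\eta_W)$ is $\F_p$ if $\dim W\in\{0,\nu,\dots,N\}$, and is zero otherwise.
\item[(c)] A projective dominant generically finite morphism $W\to W'$ of integral schemes, of degree divisible by $p$, induces the zero map $A(\eta_W)\to A(\eta_{W'})$.
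\end{enumerate}
\end{lem}

\begin{proof}
Part (b) follows from (2) and Lemma \ref{lem:psi}. For the same reason, any element of $E_{2N-1,N}(Z/K)$ vanishes on some nonempty open subset of $Z$, so it comes from a smaller closed subset. By noetherian induction this group is zero, which gives (a).

For (c), put $w=\dim W$. The maps of Lemma \ref{lem:psi}, with $n=N-w$, commute with pushforward and induce isomorphisms at the generic points of both $W$ and $W'$. It is therefore enough to see that the transfer $H^{0,0}(L,\Z/p)\to H^{0,0}(L',\Z/p)$ for a finite extension $L/L'$ is multiplication by the degree $d$. We may assume that the extension is simple. Then $\Spec L$ is a divisor in $\P^1_{L'}$, and its fundamental class maps to $c_1(\mc O(d))=d\,c_1(\mc O(1))$, which pushes forward to $d$.
\end{proof}

\begin{defn}
A projective scheme $Y$ over $K$ is \emph{essential} if the pushforward $\deg:A(Y)\to A(\Spec K)=\F_p$ is nonzero. It is \emph{minimal} if it is essential and no proper closed subscheme is essential. We write $\delta(Y)$ for the least dimension of an essential closed subscheme of $Y$, with $\delta(Y)=\infty$ if there is none.
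\end{defn}

The image of an essential scheme under a morphism is essential. A minimal scheme is reduced. It is also irreducible, because $A(Y_1)\oplus A(Y_2)\to A(Y_1\cup Y_2)$ is onto by Lemma \ref{lem:A}(a). An essential $Y$ contains a minimal subscheme of dimension $\delta(Y)$. By (a) and (b), the dimension of a minimal scheme belongs to $\{0,\nu,\dots,N\}$. By (c),
\begin{equation}\label{eq:zero}
\delta(Y)=0\ \Longrightarrow\ \text{$Y$ has a closed point of degree prime to $p$.}
\end{equation}

\subsection{}
The next two lemmas supply essential schemes.

\begin{lem}\label{lem:detect}
Let $Z$ be a smooth projective variety over a field $F$ of characteristic $p$, with $[Z]\notin I_s$. Then $Z$ is essential for some choice of $N\le\dim Z$.
\end{lem}

\begin{proof}
Let $n=\dim Z$. Consider the set of $x\in\LL$ such that $\varphi(Sx)=0$ for every Landweber--Novikov operation $S$. It is the kernel of the ring homomorphism $\LL\to\LL[b_1,b_2,\dots]\to\F_p[a_\nu][b_1,b_2,\dots]$ given by the total operation, so it is a prime ideal. It is stable under the operations. It contains $I_s$, because $I_s$ is stable and $\varphi(I_s)=0$ for reasons of degree, and it does not contain $v_s$. By (5) it equals $I_s$. So there is an operation $S$, lowering dimension by $c$ say, with $\varphi(S[Z])\ne0$. Then $N=n-c$ is a multiple of $\nu$. Let
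\[
\theta:\MGL\xrightarrow{\ S\ }\Sigma^{2c,c}\MGL\longrightarrow\Sigma^{2c,c}T
\]
be the resulting map over $\Q$.

Let $z\in\MGL_{2n,n}(F)$ be the pushforward of the fundamental class of $Z$. As $\MGL$ is defined over $\Z_{(p)}$, there is a unit map $u:\MGL\to\Psi\MGL$. It suffices to show that $\Psi\theta(uz)\ne0$, since this is the degree of the image of the fundamental class in $A(Z)$.

Let $T'=\MGL/f_{n+1}\MGL$ be the truncation of the slice tower over $\Q$. It has layers $\LL_0,\dots,\LL_n$. By Lemma \ref{lem:psi}, the image of $uz$ in $(\Psi T')_{2n,n}(F)$ corresponds to an element $\lambda\in\LL_n$. Any map $\beta$ from $\MGL$ to a spectrum whose layers vanish for $l>n$ factors through $T'$. By naturality of \eqref{eq:comp}, $\Psi\beta(uz)$ corresponds to $\beta(\lambda)$.

Apply this first to the maps $\beta:\MGL\to\Sigma^{2n,n}H\Z$ which compute Chern numbers. These are defined over $\Z_{(p)}$, since $H\Z$ is oriented, so they commute with the unit maps. Thus $\lambda$ and $Z$ have the same Chern numbers, that is, $\lambda=[Z]$. Now apply it to $\beta=\theta$. We find that $\Psi\theta(uz)$ corresponds to $\varphi(S[Z])\ne0$.
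\end{proof}

\begin{lem}\label{lem:sp}
Let $\mc Y$ be a projective scheme over $K[[z]]$. If its generic fibre is essential over $K((z))$, then its closed fibre is essential over $K$.
\end{lem}

\begin{proof}
Multiply by the class of the unit $z\in K((z))^*$ and apply the boundary map of the localisation sequence. By purity for $\Spec K\to\Spec K[[z]]$, this gives the specialisation map $A(\mc Y_{K((z))})\to A(\mc Y_K)$, which commutes with proper pushforward. For $\mc Y=\Spec K[[z]]$ it sends the pullback of a class from $\F_p$ to the pullback of the same class, up to a unit. By Lemma \ref{lem:psi} it is then an isomorphism.
\end{proof}

The degree formula takes the following form.

\begin{lem}\label{lem:degree}
Let $W$ be minimal, let $K\subset L'\subset K(W)$ with $[K(W):L']$ finite, and let $Y$ be a projective scheme over $K$ with $Y(L')\ne\emptyset$. Then $\delta(Y)\le\dim W$. If $p$ divides $[K(W):L']$, then $\delta(Y)\le\dim W-\nu$.
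\end{lem}

\begin{proof}
Choose an integral projective model $W'$ of $L'$ with a morphism to $Y$. Let $\widetilde W\subset W\times_K W'$ be the closure of the graph of $W\dashrightarrow W'$. The projection $\pi:\widetilde W\to W$ is an isomorphism over a dense open subset $U$.

Take $\alpha\in A(W)$ with $\deg\alpha\ne0$. By Lemma \ref{lem:A}(a), $\alpha|_U$ extends to some $\widetilde\alpha\in A(\widetilde W)$, and $\alpha-\pi_*\widetilde\alpha$ comes from $W\setminus U$. As $W$ is minimal, $\deg\widetilde\alpha=\deg\alpha$. So the image $\alpha'$ of $\widetilde\alpha$ in $A(W')$ has nonzero degree, and $\delta(Y)\le\delta(W')\le\dim W$.

If $p$ divides $[K(W):L']$, then $\alpha'$ comes from a proper closed subset of $W'$ by Lemma \ref{lem:A}(c). Hence $\delta(W')<\dim W$. Both numbers are multiples of $\nu$.
\end{proof}

\subsection{}
Both theorems rest on the following proposition.

\begin{prop}\label{prop:frob}
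Let $K$ have finite $p$-rank. Let $W$ be minimal, with function field $L$, and let $Y$ be a projective scheme over $K$ with a point over the subfield $K\cdot L^p$ of $L$. Then
\[
\delta(Y)\le\frac{\dim W}{p^s}.
\]
\end{prop}

\begin{proof}
Let $r$ be the $p$-rank of $K$. The absolute Frobenius of $Y$ is a finite morphism, which we write as $Y_1\to Y$. For $j\ge0$ put
\[
Y[j]=\coprod_{1\le d\le p^{r+j}}\Hilb^d_{Y_1/Y}.
\]
This scheme is projective over $Y$, hence over $K$.

Let $F/K$ be a field extension, let $y\in Y(F)$, and let $\kappa\subset F$ be the residue field of the image of $y$. The fibre of $Y_1$ over $y$ has a single point, with residue field $F\cdot\kappa^{1/p}$. The degree of this field over $F$ is the least length of a nonempty closed subscheme of the fibre. Taking $p$-th powers, we get
\begin{equation}\label{eq:lift}
\text{$y$ lifts to $Y[j](F)$}\iff[\kappa\cdot F^p:F^p]\le p^{r+j}.
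\end{equation}

Put $w_j=\delta(Y[j])$. As $[K\cdot L^p:L^p]\le p^r$, the given point lifts to $Y[0](L)$. So $w_0\le\dim W$ by Lemma \ref{lem:degree}. We claim that
\begin{equation}\label{eq:drop}
j<w_j<\infty\ \Longrightarrow\ w_{j+1}\le w_j-\nu .
\end{equation}
Let $V\subset Y[j]$ be minimal of dimension $w_j$, let $F=K(V)$, and let $y\in Y(F)$ be the image of the generic point. Since $F$ is finitely generated of transcendence degree $w_j$ over $K$, we have $[F:F^p]=p^{r+w_j}>p^{r+j}$. By \eqref{eq:lift}, $\kappa\cdot F^p\ne F$. Choose a field $F'$ with
\[
\kappa\cdot F^p\subset F'\subset F,\qquad[F:F']=p .
\]
Then $y$ is defined over $F'$, and
\[
[\kappa\cdot F'^p:F'^p]\le[\kappa\cdot F^p:F^p]\,[F^p:F'^p]\le p^{r+j+1}.
\]
So $Y[j+1](F')\ne\emptyset$, and \eqref{eq:drop} follows from Lemma \ref{lem:degree}.

By \eqref{eq:drop} there is a first $j$ with $w_j\le j$, and for this $j$
\[
w_j\le\dim W-j\nu\le\dim W-w_j\nu .
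\]
As $\nu+1=p^s$ and $\delta(Y)\le w_j$, the proposition follows.
\end{proof}

\section{Proofs of the theorems and corollaries}

\subsection{}
We need one more lemma.

\begin{lem}\label{lem:sep}
Suppose that $K$ has $p$-rank $r\le s$. Then the function field of a minimal scheme is separable over $K$.
\end{lem}

\begin{proof}
We may assume $r\ge1$. Let $t_1,\dots,t_r$ be a $p$-basis of $K$, and let $Q\subset\P^{p^r-1}_K$ be the hypersurface $\sum t^\alpha x_\alpha^p=0$, where $\alpha$ runs over $\{0,\dots,p-1\}^r$. By Mac Lane's criterion, an extension $L/K$ is inseparable exactly when $Q(L)\ne\emptyset$. If this happens for the function field of a minimal scheme, then $Q$ is essential by Lemma \ref{lem:degree}. As $\dim Q=p^r-2<\nu$, we get $\delta(Q)=0$. By \eqref{eq:zero}, $Q$ has a point over an extension of degree prime to $p$. Such an extension is separable, a contradiction.
\end{proof}

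\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $s=r+1$, and choose $e\ge1$ with $p^e>\dim X$. For $i\ge0$ let $K_i=K^{1/p^i}$, which has degree $p^{ri}$ over $K$. Let $X_i$ be the variety over $K_i$ obtained from $X$ by the isomorphism $K\to K_i$, $a\mapsto a^{1/p^i}$. View $X_i$ as a projective scheme over $K$ and put
\[
H_i=\Hilb^{p^{ri}}_{X_i/K}.
\]
Then $H_0=X$, and $H_i$ is a projective scheme containing the Weil restriction of $X_i$.

\smallskip
\emph{Step 1. For any choice of $N$, we have $\delta(H_i)\le\delta(H_{i+1})/p^{r+1}$.}

If $L/K$ is separable, then $L\otimes_KK_i$ is a field of degree $p^{ri}$ over $L$. A point of $H_i(L)$ is a finite scheme over this field, of length $p^{ri}$ over $L$, so it is the same thing as a point of $X_i(L\otimes_KK_i)$. Raising to the power $p^i$ gives
\begin{equation}\label{eq:points}
H_i(L)=X(K\cdot L^{p^i}).
\end{equation}
We may assume that $H_{i+1}$ is essential. Let $W\subset H_{i+1}$ be minimal of dimension $\delta(H_{i+1})$, and let $L=K(W)$. By Lemma \ref{lem:sep}, $L$ is separable over $K$, and hence so is $L'=K\cdot L^p$. Since $K\cdot L'^{p^i}=K\cdot L^{p^{i+1}}$, \eqref{eq:points} gives $H_i(L')=H_{i+1}(L)\ne\emptyset$. Now apply Proposition \ref{prop:frob}.

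\smallskip
\emph{Step 2. $H_e$ is essential for some $N\le p^{re}\dim X$.}

We deform $K_e/K$ to a separable extension. Put $q=p^e$ and $D=q^r$. Let $t_1,\dots,t_r$ be a $p$-basis of $K$ and let $\tau_l=t_l^{1/q}$. The field $K$ is formally \'etale over $\F_p[t_1,\dots,t_r]$. So the inclusion $K\subset K_e$ lifts to a homomorphism $K\to K_e[[z]]$ with $t_l\mapsto\tau_l^q+z\tau_l$. Extend it continuously to
\[
R=K[[z]]\longrightarrow R'=K_e[[z]],\qquad z\mapsto z .
\]
Modulo $z$ this is the inclusion $K\subset K_e$. By completeness, $R'$ is a free $R$-module of rank $D$, generated as an algebra by the $\tau_l$. Each $\tau_l$ is a root of the polynomial $x^q+zx-t_l\in R[x]$. Hence the extension $F'/F$ of fraction fields is separable of degree $D$.

Let $\mc X=X_e\otimes_{K_e}R'$ and $\mc H=\Hilb^D_{\mc X/R}$. The closed fibre of $\mc H$ is $H_e$. Let $Z$ be the Weil restriction of $\mc X_{F'}$ from $F'$ to $F$. It is smooth and projective. Over a separable closure of $F$ it is a product of $D$ varieties, each obtained from $X$ by a change of base field. So $[Z]=[X]^D$, which is not in the prime ideal $I_{r+1}$. By Lemma \ref{lem:detect}, $Z$ is essential for some $N\le D\dim X$.

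Sending an $F'$-morphism $S\otimes_FF'\to\mc X_{F'}$ to its graph defines a morphism $Z\to\mc H_F$. So $\mc H_F$ is essential, and by Lemma \ref{lem:sp} so is $H_e$.

\smallskip
With $N$ as in Step 2 we have $\delta(H_e)\le N$. By Step 1,
\[
\delta(X)\le\frac{p^{re}\dim X}{p^{(r+1)e}}<1 .
\]
The theorem now follows from \eqref{eq:zero}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twist}]
A zero cycle of degree prime to $p$ persists under extension of the base field. So we may assume that $K$ is finitely generated over $\F_p$, and hence of finite $p$-rank. Choose $N\le\dim X$ so that $X$ is essential (Lemma \ref{lem:detect}).

For $Y$ projective over $K$, let $Y^{(p)}$ be its base change by the Frobenius of $K$. The relative Frobenius $Y\to Y^{(p)}$ sends an $L$-point to a point defined over $K\cdot L^p$. Applying Proposition \ref{prop:frob} to a minimal subscheme of $Y$ of dimension $\delta(Y)$ gives $\delta(Y^{(p)})\le\delta(Y)/p^s$. Therefore $\delta(X^{(p^e)})\le\dim X/p^{es}<\nu$, so $\delta(X^{(p^e)})=0$. By \eqref{eq:zero}, $X^{(p^e)}$ has a closed point of degree prime to $p$. Finally, the isomorphism $K^{1/p^e}\to K$ identifies $X_{K^{1/p^e}}$ with $X^{(p^e)}$.
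\end{proof}

\subsection{}
\begin{proof}[Proof of Corollary \ref{cor:degen}]
Over a dense open subset $U\subset Y$, the fibres of $f$ are smooth and projective with the same Chern numbers as $Z$. The completed local ring of $Y$ at $y$ is a power series ring over $K$. A given nonzero power series stays nonzero when suitable powers of $z$ are substituted for the variables. So there is a $K$-morphism $\Spec K[[z]]\to Y$ sending the closed point to $y$ and the generic point into $U$.

The field $K'=\bigcup_aK((z^{1/p^a}))$ has $p$-rank $r$, since a $p$-basis of $K$ is a $p$-basis of $K'$. By Theorem \ref{thm:main}, the fibre of $f$ over $\Spec K'\to U$ has a zero cycle of degree prime to $p$. This cycle is defined over some $K((z^{1/p^a}))$. Its specialisation \cite[20.3]{fulton} is a zero cycle of the same degree on $f^{-1}(y)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cw}]
Put $s=r+1$. After adding sections of $H$ we may assume that $\sum e_i^s=n$. Consider the universal zero scheme over $Y=\prod_iH^0(P,H^{\otimes d_i})$. Its generic fibre $Z$ is smooth of dimension $n-m$, by Bertini's theorem. By Corollary \ref{cor:degen} it suffices to show that $[Z]\notin I_s$.

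Write $\prod_i[d_i](x)=\sum_kb_kx^k$ with $b_k\in\LL$, and let $P_k$ be a smooth intersection of $k$ general members of $|H|$ over $\overline K$. Then
\[
[Z]=\sum_{k\le n}b_k[P_k].
\]
This is the formal group law identity in the oriented theory which records Chern numbers, and it holds in every characteristic \cite{merkurjev-oriented}. By (5) of \S\ref{sec:facts}, the series $[d_i](x)$ has order exactly $e_i^s$ over the domain $\LL/I_s$. So $b_k\in I_s$ for $k<n$, while $b_n\notin I_s$. As $[P_n]$ is an integer prime to $p$, we get $[Z]\notin I_s$.
\end{proof}

\begin{rem}\label{rem:sharp}
Let $K=\F_p((t_1))\cdots((t_r))$, which has $p$-rank $r$, and let $g$ be the norm form of the extension of $\F_p$ of degree $p$. The form $\sum t^\alpha g(x_\alpha)$, with $\alpha\in\{0,\dots,p-1\}^r$, has degree $p$ and $p^{r+1}$ variables. It has no nontrivial zero over an extension of degree prime to $p$: the form $g$ stays anisotropic over the residue field, so the nonzero terms have distinct valuations. Thus the inequality in Corollary \ref{cor:cw} is sharp. By the proofs above, for $r\ge1$ the ideal $I_{r+1}$ in Theorem \ref{thm:main} cannot be replaced by $I_r$.
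\end{rem}

\begin{proof}[Proof of Corollary \ref{cor:fr}]
For $J\subset\{1,\dots,m\}$, the line bundle $\bigotimes_{i\in J}L_i^{-1}$ is the product of $\omega_P$ and an ample line bundle. Its higher cohomology vanishes, because Kodaira vanishing holds on a Frobenius split variety \cite{mr}. It has no sections unless $J$ is empty. By the Koszul resolution, the smooth generic fibre $Z$ of the universal zero scheme has $\chi(Z,\mc O_Z)=1$. The Todd genus is integral on $\LL$, so $[Z]\notin p\LL=I_1$. Apply Corollary \ref{cor:degen} with $r=0$, and note that $K$ has no nontrivial extension of degree prime to $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kk}]
The quotient is killed by the degree of any closed point of $X$. So it suffices to show that the class of each symbol $\sigma=\{t_1,\dots,t_q\}$ is divisible by $p$. If the $t_l$ are $p$-dependent, then $dt_1\wedge\dots\wedge dt_q=0$, and $\sigma\in pK^M_q(K)$ by the theorem of Bloch, Gabber and Kato \cite[Theorem 2.1]{bk}.

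Otherwise let $K_a=K(t_1^{1/p^a},\dots,t_q^{1/p^a})$. The union of the $K_a$ has $p$-rank $r-q$, and $[X]\notin I_{r-q+1}$ since $r-q+1\le i$. By Theorem \ref{thm:main}, $X$ has a point over an extension $L$ of some $K_a$ with $[L:K_a]$ prime to $p$. By the projection formula, $\sigma$ is the norm of $\{t_1^{1/p^a},\dots,t_q^{1/p^a}\}\in K_q^M(K_a)$. So $[L:K_a]\,\sigma$ is a norm from $L$, and the class of $\sigma$ has order prime to $p$.
\end{proof}

\section{Further questions}

Theorem \ref{thm:main} applies to $\F_q((t))$ with $r=1$. Our proof uses Frobenius throughout, but the statement has an obvious analogue in mixed characteristic:

\begin{ques}
Let $X$ be a smooth projective variety over a finite extension of $\Q_p$, with $[X]\notin(p,v_1)$. Does $X$ have a closed point of degree prime to $p$?
\end{ques}

A $C_1$ field of characteristic $p$ has $p$-rank at most $1$. Over such a field our condition is $[X]\notin(p)$ if the field is perfect and $[X]\notin(p,v_1)$ if it is not. The equality $\chi(X,\mc O_X)=1$ implies the first condition but not the second. So the following part of the question of Fakhruddin and Rajan is left open even at the prime $p$:

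\begin{ques}
Let $X$ be a smooth Fano variety over an imperfect $C_1$ field of characteristic $p$. Does $X$ have a closed point of degree prime to $p$?
\end{ques}

\end{document}
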